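# K3 and hyperkähler pairs and their moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the stable pair compactification of the moduli space of pairs $(X,\epsilon\Theta)$, where $X$ is a K3 surface or a hyperkähler manifold of any deformation type and $\Theta$ is an arbitrary divisor in a fixed ample class. It has a crepant modification which is locally a finite quotient of a toric variety, and each of its maximally degenerate strata has a finite cover by a projective toric variety. The main step applies to degenerating families of polarized Calabi–Yau manifolds of every kind: the stable limits of the members of a complete linear system form a toric variety over the base. As an application we obtain a semitoroidal compactification of the moduli of polarized K3 surfaces, and of hyperkähler manifolds, which is defined by stable pairs and requires no choice of divisor.

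## 1. Introduction

Compact moduli spaces of Calabi–Yau pairs with a divisor of small weight have repeatedly turned out to be toric. This happens for Losev–Manin curves [LM], and for toric varieties [KSZ, Al], where the fan is the secondary fan of [GKZ]. Alexeev and Thompson [AT] found the same behavior for their $ADE$ surfaces, which occur as components of degenerate K3 surfaces. Keel, and then Hacking, Keel and Yu [HKY], conjectured that such moduli of maximal log Calabi–Yau pairs always have finite toric covers. Alexeev, Argüz and Bousseau [AAB] proved this for log Calabi–Yau surfaces, using mirror symmetry.

For K3 surfaces themselves there are two moduli problems. One can choose a divisor canonically on each polarized surface. If the choice is *recognizable*, the resulting compactification has semitoroidal normalization [AET, AE]. Or one can allow all divisors in $|L|$, which is the counterpart of the problems above. Laza [La] described this second compactification in degree 2, and a program of Gross, Hacking, Keel and Siebert approaches it through the mirror family; see [HLL]. We know of no structure theorem for it in arbitrary degree, or in higher dimension.

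In this paper we prove such a theorem for K3 surfaces of every degree and hyperkähler manifolds of every deformation type. The proof uses the minimal model program (MMP) and Hodge theory. It needs neither a mirror nor a classification of degenerations.

The ground field is $\mathbb C$, and $\epsilon>0$ is a fixed, sufficiently small rational number.

In Section 2 we define *admissible families* $(X,L)\to S^\circ$ of polarized Calabi–Yau varieties over the interior of a toroidal variety $S$. Every smooth family with unipotent local monodromy and $h^0(L)>0$ is admissible. Let $Q\to S^\circ$ be the bundle of linear systems $|L|$, and let $\overline Q\to S$ be its normalized completion by stable pairs. Near a point $s$, the base is modeled on an affine toric variety $U_\sigma$. A *chart* at $s$ is obtained by localizing in the étale topology and extracting roots of monomials.

In Section 3 we show that polarized degenerations given in codimension one extend over the whole of a smooth base. In Section 4 we show that every degeneration over an arc extends to a toric modification of a chart. These two facts give our first main result, proved in Section 5.

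**Theorem A.** *Let $(X,L)\to S^\circ$ be an admissible family, let $N=h^0(X_b,L_b)$, and let $s\in S$. After replacing $S$ by a chart at $s$, there are a basis $\vartheta_1,\dots,\vartheta_N$ of $H^0(X,L)$ over $\mathcal O(S^\circ)$ and a fan $\operatorname{Sec}$ with support $\sigma\times(\mathbb R^N/\mathbb R)$, such that the resulting isomorphism $Q\simeq S^\circ\times\mathbb P^{N-1}$ extends to*
$$\overline Q\simeq S\times_{U_\sigma}V(\operatorname{Sec}).$$

Here $V(\operatorname{Sec})$ is the toric variety of $\operatorname{Sec}$, which we call the *secondary fan*. In particular, along an arc through $s$, the stable limit of the divisor $\sum x_p(t)\vartheta_p=0$ depends only on the leading terms of the $x_p(t)$ and of the monomials on $U_\sigma$.

In Section 6 we take a connected component $F$ of the moduli space of polarized hyperkähler manifolds $(X,L)$ of dimension $n$, with $|L|\neq\emptyset$. The case $n=2$ is that of K3 surfaces, and $L$ need not be primitive. Then $F$ is open in an arithmetic quotient $\Gamma\backslash\mathbb D$ of dimension $b_2-3$. Let $P\to F$ be the moduli space of pairs $(X,\Theta)$ with $\Theta\in|L|$, and let $\overline P$ be the normalization of its closure in the moduli of stable pairs $(X,\epsilon\Theta)$. For a toroidal compactification $\overline F{}^\Sigma$, let $\overline P{}^\Sigma$ be the normalized closure of $P$ in $\overline P\times\overline F{}^\Sigma$.

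On either space, $\Delta$ denotes the reduced divisor lying over the boundary of $\Gamma\backslash\mathbb D$, and $R$ the branch divisor of the uniformization of the interior, with its standard coefficients. We write $\lambda$ and $\mathcal V$ for the bundles on the moduli stack with fibers $H^0(\omega_X)$ and $H^0(\mathcal O_X(\Theta))$.

**Theorem B.** *For every toroidal compactification $\overline F{}^\Sigma$ the following hold.*

1. *Étale locally over $\overline F{}^\Sigma$, the space $\overline P{}^\Sigma$ is the quotient of a variety $S\times_{U_\sigma}V(\operatorname{Sec})$ by a finite group.*
2. *The period map extends to a morphism from $\overline P$ to the Baily–Borel compactification $\overline F{}^{\rm BB}$, and $\overline P{}^\Sigma\to\overline P$ is an isomorphism over $\Gamma\backslash\mathbb D$.*
3. *The morphism $(\overline P{}^\Sigma,\Delta+R)\to(\overline P,\Delta+R)$ is crepant, both pairs are log canonical, and*
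$$K_{\overline P}+\Delta+R\sim_{\mathbb Q}\frac{2(b_2-3)}{n}\,\lambda-c_1(\mathcal V).$$

The *type III locus* of $\overline P$ is the preimage of the zero-dimensional cusps. For it we obtain a global statement, the analogue of the conjecture of [HKY] for K3 surfaces and hyperkähler manifolds.

**Theorem C.** *Every irreducible component of the type III locus of $\overline P$ is the image of a projective toric variety under a finite morphism. The same holds for every log canonical center of $(\overline P,\Delta+R)$ in this locus.*

In Section 7 we return to $F$ itself. A general point of $F$ determines a cycle in $\overline P$, its fiber. Let $\overline F{}^{\rm ch}$ be the normalized closure of the set of these cycles in the Chow variety of $\overline P$.

**Theorem D.** *The variety $\overline F{}^{\rm ch}$ is a semitoroidal compactification of $\Gamma\backslash\mathbb D$.*

The closest antecedent of Theorem A is the work of Blum and Liu [BL], who construct valuatively independent bases for Calabi–Yau varieties over $\mathbb C((t))$. As there, our basis comes from combining several degenerations into one equivariant family, a method from K-stability [ABHX, Xu]. To control a moduli space one must do this uniformly for all arcs in a base of higher dimension. That is the purpose of Sections 3 and 4.

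## 2. Admissible families and their models

We use [KM, Ko13] for the singularities of the MMP, and [Ko23] for stable pairs.

### 2.1. Charts

Let $(S,S^\circ)$ be étale locally isomorphic to a toric variety with its torus, and fix $s\in S$. On an affine étale neighborhood of $s$ there is a smooth morphism $S\to U_\sigma$. Here $\sigma$ is a strictly convex cone of full dimension, $s$ maps to the fixed point, and $S^\circ$ is the preimage of the torus $T\subset U_\sigma$.

The *root cover* $S^{[e]}\to S$ is the pullback of the $e$-th power map of $U_\sigma$. It is Galois, with a single point over $s$. A *chart* at $s$ is the result of a sequence of affine étale neighborhoods and root covers. It again has a morphism to $U_\sigma$ of the above kind.

For a rational ray $\rho\subset\sigma$, put $S_\rho=S\times_{U_\sigma}U_\rho$. This is a smooth variety, and the complement of $S^\circ$ in it is a smooth divisor $D_\rho=\{t=0\}$. The cover $S^{[e]}_\rho\to S_\rho$ has ramification index $e$ along $D_\rho$.

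**Lemma 2.1.** *Let $W$ be $S^\circ$ or $D_\rho$. Every finite étale cover of $W$, and every gerbe over $W$ with finite stabilizers, becomes trivial on a suitable chart.*

*Proof.* The point $s$ has a basis of analytic neighborhoods whose preimages in $W$ are homotopy equivalent to a compact torus. A root cover induces multiplication by $e$ on its fundamental group, and by $e^2$ on its second cohomology. By the comparison theorem [SGA4, XVI.4.1], this also describes finite covers and cohomology with finite coefficients over the strict henselization of $S$ at $s$. So finite covers become trivial. For a gerbe, first make its band constant. It is then given by a class in $H^2$ with coefficients in the center, and this class dies on a root cover. ∎

### 2.2. Models and stable pairs

**Definition 2.2.** An *admissible family* is a flat projective morphism $f\colon X\to S^\circ$ with a relatively ample line bundle $L$, such that:

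1. the fibers are irreducible of dimension $n$, with canonical singularities, trivial canonical sheaf, and $h^0(L_b)>0$;
2. the line bundle $\lambda=f_*\omega_{X/S^\circ}$, with the metric $\|\Omega\|^2=\int_{X_b}|\Omega|^2$, is isometric to the smallest nonzero step of the Hodge filtration of a polarized integral variation of Hodge structure on $S^\circ$ with unipotent local monodromy.

**Definition 2.3.** A *smooth base* is a smooth variety $B$ with a morphism to $S$, such that the preimage $B^\circ$ of $S^\circ$ is the complement of a simple normal crossing (snc) divisor $D$. We write $X^\circ$ for the pullback of $X$ to $B^\circ$.

A *model* over $B$ is an extension of $(X^\circ,L)$ to a normal variety $X_B$, flat and projective over $B$, with the following properties. The fibers are slc, the canonical sheaf is trivial locally over $B$, and $L$ is a relatively ample $\mathbb Q$-Cartier divisorial sheaf.

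By inversion of adjunction $(X_B,f^*D)$ is lc, so $X_B$ has canonical singularities. Hence $L$ is Cohen–Macaulay [KM, 5.25], and flat over $B$. By Kawamata–Viehweg vanishing, $\mathcal E=f_*L$ is locally free and commutes with base change. We write $\mathbb P(\mathcal E)$ for its bundle of lines, and $Q=\mathbb P(f_*L)\to S^\circ$.

By [KX] (see also [Bi]), for small $\epsilon$ the pairs $(X_b,\epsilon\Theta)$ parameterized by $Q$ have a projective closure $M$ in the coarse moduli space of stable pairs, and their stable limits have $K\sim_{\mathbb Q}0$. We use two consequences.

- **(M1)** For a model over $B$, the points of $\mathbb P(\mathcal E)$ at which $(X_b,\epsilon\Theta)$ is stable form an open set $\mathbb P(\mathcal E)^{\rm st}$, which maps to $M$.
- **(M2)** Let $C$ be a curve germ mapping to $S$, with a lift of the punctured germ to $Q$. After a finite base change, there is a model over $C$ for which this lift extends to $\mathbb P(\mathcal E)^{\rm st}$.

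In (M2) the model is the stable reduction, with $L=\mathcal O(\Theta)$. Its canonical divisor is vertical and $\mathbb Q$-linearly trivial. So it is an integral multiple of the reduced central fiber, and is trivial.

The fibers $X_b$ are not uniruled, so the linear algebraic group of automorphisms preserving $L_b$ is finite. Thus $Q\to S^\circ\times M$ is finite.

**Definition 2.4.** Let $\overline Q$ be the normalization of $S\times M$ in $Q$. It is projective over $S$ and equals $Q$ over $S^\circ$. The components of $\overline Q\setminus Q$ are the *boundary divisors*. The orders of the monomials along a boundary divisor form a nonzero vector of $\sigma$, which spans the *ray* of that divisor.

### 2.3. Volume forms

We need the following case of [BJ, Theorem A and §8]. Let $Z$ be smooth and projective over a curve germ with parameter $t$. Let $\Omega$ be a relative top form, regular for $t\ne0$. Suppose that $\eta=\Omega\wedge dt/t$ has at least one pole, that all its poles are simple, and that $Z_0\cup\operatorname{div}\eta$ is snc. Let $d+1$ be the largest number of polar components through a point. Then
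$$\int_{Z_t}|\Omega|^2\ \sim\ \frac{(2\pi\log|t|^{-1})^d}{d!}\sum_W b_W\int_W|\operatorname{Res}_W\eta|^2. \tag{2.1}$$
The sum is over the components $W$ of the intersections of $d+1$ polar divisors. The number $b_W$ is positive, and equals $1$ if these divisors have multiplicity one in $Z_0$.

The same formula holds for a dlt pair $(Z,Z_{0,\rm red})$ with $\operatorname{div}\eta=-Z_{0,\rm red}$. Indeed, a log resolution which is an isomorphism over the snc locus creates no new poles.

Below, $dz$ denotes a local generator of $\omega_B$. "A divisor" upstairs means a prime divisor on a normal birational model of $X^\circ$ proper over $B$.

**Definition 2.5.** An algebraic generator $\Omega$ of $\lambda$ on $B^\circ$ is *normalized* if the following holds over the generic point of each component $\{t=0\}$ of $D$. The form $\Omega\wedge dz/t$ has at most a simple pole along every divisor, and has a pole along some divisor on which $t$ has order one.

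A normalized form exists locally on $B$ if the family has a model, or a semistable birational model, over the generic points of $D$. One takes a generator of the direct image of the relative canonical sheaf.

**Lemma 2.6.** *Let $\Omega$ be normalized.*

1. *It generates the canonical extension of $\lambda$ to $B$.*
2. *The form $\Omega\wedge dz$ has no poles. For any local coordinates $z_1,\dots,z_r$ on $B$, the form $\Omega\wedge dz/(z_1\cdots z_r)$ has at most simple poles.*
3. *Let $(t,h)$ be local coordinates with $D=\{t=0\}$. There are an integer $d$ and a positive continuous function $\mu$ such that, for each $h$, one has $\|\Omega\|^2\sim\mu(h)(2\pi\log|t|^{-1})^d/d!$ as $t\to0$.*

*Proof.* On a general curve transversal to $D$, the norm of $\Omega$ and its inverse grow at most like a power of $\log|t|^{-1}$, by (2.1). The same holds for a local generator of the canonical extension, by Schmid's norm estimates [Sch]. Their ratio is therefore a unit, which proves (1).

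By (1) and the nilpotent orbit theorem, $\|\Omega\|^2$ has logarithmic growth along $D$. Hence $\|\Omega\|^2|z_1\cdots z_r|^{-2c}$ is locally integrable for $0\le c<1$. By Fubini's theorem, every divisor $E$ satisfies
$$\operatorname{ord}_E(\Omega\wedge dz)+1>c\,\operatorname{ord}_E(z_1\cdots z_r).$$
Taking $c=0$ and $c\to1$ gives (2).

The nilpotent orbit theorem also writes $\|\Omega\|^2$ as a polynomial in $\log|t|$ whose coefficients are real analytic in $(t,h)$. At $t=0$, its degree is determined by the weight of $\Omega$ in the limit mixed Hodge structure. The Hodge numbers of that structure are constant along $D$. So the degree does not depend on $h$, and the leading coefficient gives (3). ∎

Part (2) is an analytic form of inversion of adjunction for the canonical bundle formula; compare [Am].

**Definition 2.7.** Suppose that normalized forms exist locally on $B$. A normal variety $Y$, projective over $B$ and with a birational morphism $Y^\circ\to X^\circ$ over $B^\circ$, is *crepant* if $\operatorname{div}(\Omega\wedge dz)=0$ on $Y$.

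**Lemma 2.8.** *A crepant variety $f\colon Y\to B$ has canonical singularities, and $(Y,f^*\{z_1\cdots z_r=0\})$ is lc for all local coordinates. The morphism $f$ is flat with slc fibers. The fibers over $B^\circ$ are normal and birational to those of $X^\circ$.*

*Proof.* The first assertions are Lemma 2.6(2). In particular $Y$ is Cohen–Macaulay. Repeated adjunction to the Cartier divisors $z_i=0$ shows that the fibers are slc of dimension $n$. So $f$ is flat.

The crepant morphism $Y^\circ\to X^\circ$ is an isomorphism over the smooth locus. Thus for $b\in B^\circ$, one component of $Y_b$ is birational to $X_b$. The form $\Omega$ has poles along the conductor of this component. Since $X_b$ is canonical, that conductor is empty. As $Y_b$ is connected and $S_2$, it is irreducible and normal. ∎

## 3. Extension of models from codimension one

A *terminalization* will always be projective, crepant and $\mathbb Q$-factorial.

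**Lemma 3.1.** *Suppose that normalized forms exist locally on $B$. Let $Y_1$ be $\mathbb Q$-factorial and projective over $B$, with $Y_1^\circ$ a terminalization of $X^\circ$. Assume one of the following, and define $G$ accordingly.*

- *(a) $Y_1$ is terminal, $\Delta_1=0$, and $G=\operatorname{div}(\Omega\wedge dz)$.*
- *(b) $D=\{t=0\}$ is smooth, $\Delta_1$ is its reduced preimage, $(Y_1,\Delta_1)$ is dlt, and $G=\operatorname{div}(\Omega\wedge dz/t)+\Delta_1$.*

*Then the $(K_{Y_1}+\Delta_1)$-MMP with scaling over $B$ terminates, and it contracts $G$.*

*Proof.* The divisor $G$ represents $K_{Y_1}+\Delta_1$. It lies over $D$, and is effective by Lemma 2.6(2). In case (b), subtracting a small multiple of $f^*D$ makes the pair klt without changing the MMP.

A klt pair with a good minimal model over a dense open subset of the base has one over the whole base, and then the MMP with scaling terminates [HX, Theorem 1.1 and Corollary 2.9]. So $G$ becomes semiample over $B$.

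A section of $\mathcal O(mG)$ is a rational function on $B$, because $G$ is vertical. It has no pole along $D$, as one sees by testing on the divisor provided by Definition 2.5. Hence $f_*\mathcal O(mG)=\mathcal O_B$. On the minimal model some $\mathcal O(mG)$ is thus generated by the section $1$, which means that $G=0$ there. ∎

**Theorem 3.2.** *Let $B$ be a smooth base, and let $B^1\subset B$ be an open set containing $B^\circ$ and the generic points of $D$. Every model $X^1$ over $B^1$ extends uniquely to a model over $B$.*

*Proof.* An extension must be $\operatorname{Proj}\bigoplus_m j_*f_*L^{[m]}$, where $j\colon B^1\to B$. So it is unique, and the question is local. We may therefore assume that a normalized form exists.

Choose a normal projective extension $\overline X$ of $X^1$ over $B$. Resolve it and run the MMP over $\overline X$. The result $Y_1$ is terminal, and over $B^1$ it is a terminalization of $X^1$. Lemma 3.1(a) gives a $\mathbb Q$-factorial crepant variety $Y$, equal to $Y_1$ over $B^1$.

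By Lemma 2.8, no divisor of $Y$ lies over $B\setminus B^1$. So the pullback of $L$ extends uniquely to a $\mathbb Q$-divisor class $L_Y$, which is big over $B$. Since $Y$ is klt with trivial canonical divisor, $L_Y$ has an ample model $X_B$ over $B$ by [BCHM]. It extends $X^1$. It is a birational contraction of $Y$, hence crepant, hence flat with slc fibers. Its polarization is an integral divisor, because this can be checked over $B^1$. ∎

## 4. Extension of models from arcs

In this section $D=\{t=0\}$ is smooth.

**Definition 4.1.** A *dlt family* over $B$ is a $\mathbb Q$-factorial crepant variety $Y$ such that $Y^\circ$ is terminal and $(Y,f^*D)$ is dlt. In particular $f^*D=\sum E_i$ is reduced. The family is *split* if the nonempty fibers of each $E_i\to D$ are connected.

Let $Z$ be a stratum of $\sum E_i$. It is normal and Cohen–Macaulay. For coordinates $(t,h_1,\dots,h_k)$, the pair $(Y,f^*\{th_1\cdots h_k=0\})$ is lc. Adjunction, as in Lemma 2.8, shows that $Z\to D$ is flat with reduced fibers.

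The next proposition says that no new components appear over special points of $D$. For K3 surfaces, the $\lambda$-families of [AE] play a similar role.

**Proposition 4.2.** *Let $Y\to B$ be a dlt family, and let $C$ be a smooth curve germ transversal to $D$ at any point $b$.*

1. *The only divisors over $Y_C$ which lie over $b$, and along which $\Omega\wedge dt$ has order zero, are the components of $Y_b$.*
2. *The connected components of each $E_{i,b}$ are irreducible.*

*Proof.* Choose étale coordinates $(t,h)$ with $C=\{h=0\}$, and assume that $D$ is connected. The variety $Y_C$ is normal and $(Y_C,Y_b)$ is lc. Let $Y'\to Y_C$ be a dlt modification which is an isomorphism over the snc locus.

By [Ko13, Theorem 4.40], the minimal strata of a dlt pair with trivial log canonical class over a curve germ, with connected fiber, all have the same dimension. This applies to $Y'$, and to $Y$ over the generic point of $D$. By (2.1) and Lemma 2.6(3), the codimension is $d+1$ in both cases, with the same $d$.

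*Step 1. Let $Z$ be a minimal stratum of $Y$, and $W$ a component of $Z_b$. Then $(Y_C,Y_b)$ is snc at the generic point of $W$.*

Let $E_0,\dots,E_d$ be the divisors containing $Z$. Near the generic point of $W$, take a finite Galois cover, étale in codimension one, on which they become Cartier. Let $W'$ lie over $W$. By repeated adjunction, the intersection of these Cartier divisors with the divisors $h_j=0$ is reduced. So their equations form a regular system of parameters at the generic point of $W'$.

In particular, the preimage $Z'$ of $Z$ is regular there, with parameters $h_j$. The inertia group of $W'$ fixes these parameters and the residue field, so it acts trivially on $Z'$. But the cover is étale over the generic point of $Z$, where $Y$ is smooth. So the inertia group is trivial. Thus $(Y,f^*\{th_1\cdots h_k=0\})$ is snc at the generic point of $W$, which proves the claim.

Consequently each such $W$ is birational to a minimal stratum of $Y'$ with $b_W=1$.

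*Step 2. Let $\Omega_Z$ be the residue of $\Omega\wedge dt/t$ on the fibers of $Z\to D$. Along a general curve $A\subset D$ through $b$,*
$$\lim_{h\to0}\int_{Z_h}|\Omega_Z|^2=\sum_{W\subset Z_b}\int_W|\Omega_Z|^2. \tag{4.1}$$

For general $h$, formula (2.1) gives
$$\mu(h)=\sum_Z\int_{Z_h}|\Omega_Z|^2. \tag{4.2}$$
So the integrals on the left of (4.1) are bounded. By adjunction, $(Z_A,Z_b)$ is lc and $\Omega_Z$ generates its relative canonical sheaf. Apply (2.1) to a dlt modification of this pair. Boundedness forces the components of its central fiber to be disjoint. Each connected component of that fiber contains the strict transform of some $W$. Hence the components are exactly these strict transforms. They have multiplicity one, and (4.1) follows.

*Step 3. The $W$ are all the minimal strata of $Y'$.*

By (4.1), (4.2) and the continuity of $\mu$,
$$\mu(0)=\sum_Z\sum_{W\subset Z_b}\int_W|\Omega_Z|^2.$$
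On the other hand, (2.1) for $Y'$ expresses $\mu(0)$ as this sum plus a positive term for each further minimal stratum. So there is no further one.

Every component of $Y'_b$ contains a minimal stratum, and $Y'\to Y_C$ is an isomorphism at the generic point of each $W$. So no component of $Y'_b$ is exceptional. A divisor as in (1) is an lc place on which $t$ has order one. Its center on $Y'$ is a stratum, whose codimension is at most that order. This proves (1).

Finally, suppose that two components of $E_{i,b}$ meet. Their intersection is a union of lc centers of $(Y_C,Y_b)$, so it contains some $W$. This contradicts the smoothness of $E_{i,b}$ at the generic point of $W$, proved in Step 1. ∎

**Proposition 4.3.** *For every rational ray $\rho\subset\sigma$ there is a chart such that, for every further chart $S'$, a split dlt family over $S'_\rho$ exists.*

*Proof.* By [KKMS], after a root cover the family has a semistable birational model over the generic points of $D_\rho$. This remains true on all further charts.

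On any such chart, extend the semistable model to a log resolution of a projective closure $\overline X$ of $X^\circ$. Take the reduced preimage of $D_\rho$ as boundary. Run the MMP over $\overline X$, and then apply Lemma 3.1(b). The form $\Omega\wedge dz/t$ has a pole along each surviving boundary component. By Lemma 2.6(2), such a component dominates a component of $D_\rho$. So it has multiplicity one, and we obtain a dlt family.

Let $Y$ be one such family, on a first chart. Its strata are flat and proper over $D_\rho$ with reduced fibers, so their Stein factorizations are étale. By Lemma 2.1 these become trivial on a second chart.

Let $S'$ lie over the second chart, and let $E$ be a boundary component of a dlt family over $S'_\rho$. Then $E$ is an lc place of the base change of $(Y,f^*D_\rho)$. Its center $Z$ is a component of the base change of a stratum. The base change is toroidal at the generic point of $Z$, with an equation $x_0\cdots x_j=t^e$. So $E$ is a toroidal divisor, and $\mathbb C(E)$ is purely transcendental over $\mathbb C(Z)$. The generic fiber of $Z\to D'_\rho$ is geometrically irreducible, so the same holds for $E$. By Zariski's connectedness theorem, the family is split. ∎

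**Theorem 4.4.** *Suppose that a split dlt family $Y\to B$ exists. Then there is a countable set of models over $B$ with the following property. Every model $(X^*,L^*)$ over a curve germ $C$ transversal to $D$ is the restriction of one of them.*

*Proof.* Let $b=C\cap D$, and let $E_1,\dots,E_\nu$ be the components of $f^*D$ meeting $Y_b$. By Proposition 4.2(2), the $V_i=E_{i,b}$ are the irreducible components of $Y_b$. The form $\Omega|_C$ generates $\omega_{X^*/C}$, by Lemma 2.6(1). So by Proposition 4.2(1), every component of $X^*_b$ is one of the valuations $V_i$.

Fix a divisor $L_0$ on $Y$ extending the pullback of $L$. There are rational numbers $c_i$ such that $L_Y=L_0+\sum c_iE_i$, restricted to $Y_C$, agrees with the pullback of $L^*$ at the generic point of every $V_i$. Run the $L_Y$-MMP over $B$ and pass to the ample model $(X',L')$, using [BCHM]. It extends $(X^\circ,L)$ and depends only on the $c_i$. We show that it is a model restricting to $(X^*,L^*)$.

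*Step 1. The map $X'\dashrightarrow Y$ is an isomorphism at every generic point of $X'_b$.*

Let $Y_j$ be any variety occurring in this process, including the bases of the flips and $X'$. It is crepant. A terminalization $Y''$ of $Y_j$ contains all the divisors $E_i$. The fiber $Y''_b$ has at most $\nu$ components, by Proposition 4.2(1). Each of them lies on exactly one $E_i$, since $Y''\to B$ is smooth at its generic point. And each $E_i$ contains at least one. Hence every $E_i$ has irreducible fiber over $b$ on $Y''$. The same is then true on $Y_j$, if $E_i$ is not contracted there.

Each contraction in the process is crepant. So it is an isomorphism over the smooth locus of its target, which contains the generic points of the fiber over $b$. By irreducibility, as long as $E_i$ survives, every step is an isomorphism at the generic point of $E_{i,b}$. This proves the claim.

*Step 2. For $m$ sufficiently divisible, $H^0(X'_C,mL')=H^0(X^*,mL^*)$.*

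A section of $mL^*$ is regular along every $V_i$, as a section of $mL_Y$. By Step 1 and normality, it is a section of $mL'$ on $X'_C$. Conversely, $H^0(X'_C,mL')$ is generated by restrictions of sections on $X'$. These are sections of $mL_Y$. So their restrictions are regular along every $V_i$, and in particular on $X^*$.

Thus $(X'_C,L')=(X^*,L^*)$. By Step 1, the coefficients of $L'$ are integers, because those of $L^*$ are. By Lemma 2.8, $(X',L')$ is a model. ∎

## 5. The secondary fan

### 5.1. The boundary divisors

A model over $S_\rho$ gives, by (M1), a birational morphism $\mathbb P(\mathcal E)^{\rm st}\to\overline Q$.

**Definition 5.1.** A boundary divisor of $\overline Q$ with ray $\rho$ is *linear* if, for some model over $S_\rho$, it is the birational image of a component of $\mathbb P(\mathcal E)^{\rm st}|_{D_\rho}$.

**Proposition 5.2.** *On a suitable chart, all boundary divisors of $\overline Q$ are linear.*

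*Proof.* Passing to a chart replaces $\overline Q$ by its normalized base change. This creates no new rays, and divisors lying over linear ones are linear. So we may assume that the conclusion of Proposition 4.3 holds for each of the finitely many rays that occur.

Let $\Delta_0$ be a boundary divisor, with ray $\rho$. Let $x$ be a general point of $\Delta_0$, so that $x$ lies on no other boundary divisor and the map to $S_\rho$ is defined at $x$. Take an arc through $x$ with generic point in $Q$, and let $a>0$ be the order of $t$ on it.

Choose $e$ sufficiently divisible, and make a base change of the arc with ramification index $e/a$. The new arc $C$ lifts to $S^{[e]}_\rho$ and is transversal to its boundary. By (M2), it carries a model for which the given divisor has a stable limit. By Theorem 4.4, this model extends to a model over $S^{[e]}_\rho$, taken from a fixed countable set. Hence $x$ is in the image of a component $G$ of the boundary of $\mathbb P(\mathcal E)^{\rm st}$. That image is irreducible and lies in the boundary of $\overline Q$, so it lies in $\Delta_0$.

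Only countably many $G$ occur as $x$ varies. So one of them dominates $\Delta_0$. This means that, on the chart $S^{[e]}$, some divisor over $\Delta_0$ is linear. The other divisors over $\Delta_0$ are its Galois conjugates, and are linear too. It remains to take a common multiple of the integers $e$ for all $\Delta_0$. ∎

### 5.2. A common basis

Work on such a chart, and assume $s\notin S^\circ$, as otherwise Theorem A is clear. Shrink $S$ so that all the boundary divisors $\Delta_1,\dots,\Delta_k$ meet the fiber over $s$. Let $\rho_i$ be their rays, with primitive generators $u_i$. Let $\mathcal E_i$ be the bundles on $S_{\rho_i}$ given by the corresponding models. The $\rho_i$ need not be distinct. They include the edges of $\sigma$, since $\overline Q\to S$ is surjective.

Define
$$\widehat S=S\times_{U_\sigma}(\mathbb A^k\times T),\qquad (y,c)\longmapsto c\prod_i u_i(y_i)\in U_\sigma .$$
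This is an affine smooth base with boundary $y_1\cdots y_k=0$. The torus $H=\mathbb G_m^k$ acts on it over $S$ by
$$\tau\cdot(y,c)=\Bigl(\tau y,\ c\prod_i u_i(\tau_i)^{-1}\Bigr).$$
One has $\widehat S^\circ=S^\circ\times H$. Since the $u_i$ generate the cone $\sigma$, the invariant ring is $\mathcal O(S)$. The unique closed orbit over $s$ is $O=\{s\}\times\{0\}\times T$.

Any invariant closed set disjoint from $O$ can therefore be removed by shrinking $S$. In particular, we may assume that the smooth divisors $\{y_i=0\}$ are irreducible. The open set $\widehat S_i=\{y_j\ne0\text{ for }j\ne i\}$ is an $H$-torsor over $S_{\rho_i}$. So $D_{\rho_i}$ is irreducible as well. We denote its valuation by $v_i$.

**Proposition 5.3.** *After shrinking $S$, there are a basis $\vartheta_1,\dots,\vartheta_N$ of $H^0(X,L)$ over $\mathcal O(S^\circ)$ and integers $a_{ip}$ such that, for every $i$,*
$$H^0(S_{\rho_i},\mathcal E_i)=\Bigl\{\sum_p g_p\vartheta_p\ :\ g_p\in\mathcal O(S^\circ),\ v_i(g_p)\ge a_{ip}\Bigr\}.$$

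*Proof.* Pull back the $i$-th model to $\widehat S_i$. These pullbacks glue to an $H$-equivariant model over $\bigcup\widehat S_i$. By Theorem 3.2 it extends to $\widehat S$. The resulting sheaf $\widehat{\mathcal E}$ is locally free. It is equivariant, because it is the direct image of its restriction to $\bigcup\widehat S_i$.

The stabilizer of a point of $O$ is diagonalizable, and its characters extend to $H$. So $\widehat{\mathcal E}|_O$ has a basis of homogeneous sections. Lift them to homogeneous sections on the affine variety $\widehat S$. The locus where they fail to be a basis is closed, invariant and disjoint from $O$, so we may remove it.

Homogeneous sections have the form $\vartheta_p\prod_i y_i^{a_{ip}}$ with $\vartheta_p\in H^0(X,L)$. Restricting to $\widehat S^\circ$ and to the $\widehat S_i$ gives the assertion. ∎

The same argument shows that any given line bundle on $S^\circ$ becomes trivial after shrinking $S$. Indeed, its pullback extends equivariantly to the smooth variety $\widehat S$.

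### 5.3. Proof of Theorem A

Write a section of $L$ as $\sum x_p\vartheta_p$, so that $Q=S^\circ\times\mathbb P^{N-1}$. By Propositions 5.2 and 5.3, the order along $\Delta_i$ is induced by the valuation
$$w_i\Bigl(\sum_\beta g_\beta x^\beta\Bigr)=\min_\beta\Bigl(v_i(g_\beta)+\sum_p a_{ip}\beta_p\Bigr).$$

Let $A$ be a relatively ample line bundle on $\overline Q$. After shrinking $S$, its restriction to $Q$ is $\mathcal O(q)$ for some $q>0$. Since $\overline Q$ is normal, there are integers $c_i$ with
$$H^0(\overline Q,mA)=\bigl\{\Phi\in\mathcal O(S^\circ)[x_1,\dots,x_N]_{mq}\ :\ w_i(\Phi)\ge mc_i\text{ for all }i\bigr\}.$$

These conditions bound the $v_i(g_\beta)$ separately for each $\beta$. A module $\{g\in\mathcal O(S^\circ): v_i(g)\ge n_i\text{ for all } i\}$ is a graded piece of
$$\mathcal O(\widehat S)=\mathcal O(S)\otimes_{\mathcal O(U_\sigma)}\mathcal O(\mathbb A^k\times T).$$
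So it is the pullback from $U_\sigma$ of the span of the monomials satisfying the same bounds.

Hence $\bigoplus_m H^0(\overline Q,mA)$ is the pullback to $S$ of the graded monomial algebra of the rational polyhedron
$$\Bigl\{(\chi,\beta)\ :\ \beta_p\ge0,\ \ \sum_p\beta_p=q,\ \ \langle\chi,u_i\rangle+\sum_p a_{ip}\beta_p\ge c_i\Bigr\},$$
where $\chi$ runs over the real span of the characters of $T$. Its normal fan $\operatorname{Sec}$ has support $\sigma\times(\mathbb R^N/\mathbb R)$. Taking Proj proves the theorem. ∎

## 6. Moduli of K3 and hyperkähler pairs

### 6.1. Families near the boundary

Let $\ell=c_1(L)$, and let $\mathbb D$ be a connected component of the period domain of the lattice $\ell^\perp$, of signature $(2,b_2-3)$. Let $\Gamma$ be the polarized monodromy group. By the global Torelli theorem, $\Gamma$ is arithmetic and $F\to\Gamma\backslash\mathbb D$ is an open embedding [Ma, Theorem 1.10].

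Let $\Gamma'\subset\Gamma$ be a neat normal subgroup of finite index. Every toroidal compactification of $\Gamma'\backslash\mathbb D$ is a base of the kind considered in §2.1, with unipotent local monodromy [AMRT].

**Lemma 6.1.** *Every point of a toroidal compactification of $\Gamma'\backslash\mathbb D$ has a chart $S$ with an admissible family over $S^\circ$, whose general fiber is the polarized manifold with the given period.*

*Proof.* Let $\mathcal W$ be the separated Deligne–Mumford stack of polarized varieties with canonical singularities, trivial canonical sheaf and the given Hilbert polynomial [Vi, Ko23]. We include a trivialization of $\det H^0(L)$ in the data, so that $\mathcal W$ carries a universal line bundle. Let $\mathcal F'$ be the stack of our polarized manifolds, with this trivialization and with $\Gamma'$-level structure. Let $\mathcal G$ be the normalization of $(\Gamma'\backslash\mathbb D)\times\mathcal W$ in $\mathcal F'$. Its coarse space is birational to $\Gamma'\backslash\mathbb D$.

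Every point of $\mathbb D$ is the period of a marked manifold, in the given component of the marked moduli space, on which $\ell$ is nef and big. This follows from the surjectivity of the period map, [Ma, Theorem 6.18] and the MMP; see also [OO, §8]. Take the Kuranishi family of this manifold preserving $\ell$, and contract it by a multiple of $L$. By the base point free theorem and vanishing, the result is a family in $\mathcal W$. By local Torelli, it gives a local analytic section of $\mathcal G\to\Gamma'\backslash\mathbb D$.

A separated birational morphism with local sections is an isomorphism. A normal Deligne–Mumford stack with local sections over its coarse space is a gerbe. So $\mathcal G$ is a gerbe over $\Gamma'\backslash\mathbb D$, and by Lemma 2.1 it has a section on a chart.

For the resulting family, $\lambda=(H^{2,0})^{\otimes n/2}$. By the Fujiki relation, this identification is an isometry up to a constant. Thus the $(n/2)$-th tensor power of the variation $\ell^\perp$ makes the family admissible. ∎

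For such a chart there is a natural generically finite morphism $\varphi\colon\overline Q\to\overline P$. From now on we choose charts on which the conclusions of Proposition 5.2 and Theorem A hold. Let $\Delta_Q$ be the sum of the boundary divisors of $\overline Q$.

### 6.2. Proof of Theorem B

(1) Use the fan $\Sigma$ for $\Gamma'$ as well, and localize strictly at a point of $\overline F{}^\Sigma$. A root cover adjoins the $e$-th roots of all functions invertible on the interior. So $S$ is Galois over this localization.

For $g$ in the Galois group, the isomorphisms $g^*(X,L)\simeq(X,L)$ in $\mathcal G$ form a finite étale cover of $S^\circ$. By Lemma 2.1, we may assume that all these covers are trivial. The pairs consisting of $g$ and such an isomorphism then form a finite group $G$, which acts on $\overline Q$. The morphism from $\overline Q/G$ to the localization of $\overline P{}^\Sigma$ is finite and birational. Its target is normal, so it is an isomorphism.

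(2) The stable limits are Gorenstein with trivial canonical sheaf. The sheaf $\mathcal O(\Theta)$ is flat and commutes with base change [Ko23, Proposition 2.79 and Theorem 4.33], and it has no higher cohomology on the fibers [Fu]. So $\lambda$ and $\mathcal V$ are vector bundles on the normalized moduli stack, and their determinants define $\mathbb Q$-line bundles on $\overline P$.

Near the generic point of a boundary divisor, $\overline Q$ equals $\mathbb P(\mathcal E)^{\rm st}$ for a model over some $S_\rho$. The stable family there is the pullback of that model. By Lemma 2.6(1), $\varphi^*\lambda$ is therefore the pullback of the canonical extension from $S$. That extension comes from an ample $\mathbb Q$-line bundle on $\overline F{}^{\rm BB}$ [Mu].

Hence every curve contracted by $\overline P{}^\Sigma\to\overline P$ is contracted in $\overline F{}^{\rm BB}$. Since $\overline P$ is normal, the period map extends to it. The second assertion follows, because $\overline F{}^\Sigma\to\overline F{}^{\rm BB}$ is an isomorphism over the interior.

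(3) Put $\kappa=2(b_2-3)/n$. On $\mathbb D$ one has $\omega_{\mathbb D}\simeq(H^{2,0})^{\otimes(b_2-3)}$. By [Mu] this extends to $K_{S_\rho}+D_\rho\sim_{\mathbb Q}\kappa\lambda$. On $\mathbb P(\mathcal E)^{\rm st}$ one has $\mathcal V=\mathcal E\otimes\mathcal O(1)$, and the Euler sequence identifies the relative canonical sheaf with $\det\mathcal V^{-1}$.

On $Q$, these isomorphisms do not depend on the model. Since they extend over the generic point of every boundary divisor, they give
$$K_{\overline Q}+\Delta_Q\sim_{\mathbb Q}\varphi^*\bigl(\kappa\lambda-c_1(\mathcal V)\bigr). \tag{6.1}$$
A suitable power of this isomorphism is compatible with changes of chart and with the groups $G$.

Locally in the analytic topology, $Q$ is the bundle of linear systems of a Kuranishi family, independently of the chart. The divisor $R$ is $\sum(1-1/m_j)R_j$, where $m_j$ is the ramification index of $Q\to\overline P$ over $R_j$. By (1) and the Hurwitz formula, $K_{\overline Q}+\Delta_Q$ is the pullback of $K_{\overline P{}^\Sigma}+\Delta+R$.

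So by (6.1), the last divisor is $\mathbb Q$-linearly equivalent to the pullback of $\kappa\lambda-c_1(\mathcal V)$ from $\overline P$. This proves crepancy and the formula. Finally, $(\overline Q,\Delta_Q)$ is lc, since $K_{\overline Q}+\Delta_Q$ is $\mathbb Q$-Cartier and $\Delta_Q$ is part of the toric boundary. Hence the other two pairs are lc. ∎

The proof of (6.1) applies to charts on any toroidal compactification of $\Gamma'\backslash\mathbb D$, whether or not its fan is $\Gamma$-invariant. Thus $\varphi\colon(\overline Q,\Delta_Q)\to(\overline P,\Delta+R)$ is always crepant.

### 6.3. Proof of Theorem C

Let $c$ be a zero-dimensional cusp, given by a primitive isotropic vector $\delta\in\ell^\perp$. We shall cover the entire fiber $\overline P_c$ by a single fiber of a single chart.

Let $\Lambda=\delta^\perp/\delta$, where $\delta^\perp$ is taken in $\ell^\perp$. Let $\mathcal C$ be the open positive cone of this hyperbolic lattice, and $\mathcal C^+$ its rational closure. An admissible fan on $\mathcal C^+$ is locally finite in $\mathcal C$, and has finitely many orbits under the stabilizer $\Gamma_\delta$. Choose representatives of the cones meeting $\mathcal C$, and let $\sigma_0$ be the cone spanned by their stars. It is rational polyhedral, and the $\Gamma_\delta$-translates of its interior cover $\mathcal C$.

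Fix $\xi\in\mathcal C\cap\Lambda$ and integral generators $u_j$ of $\sigma_0$. Choose an integer $m\ge3$ larger than all the $u_j\cdot\xi$, and choose $\Gamma'$ acting trivially modulo $m$. For $\gamma\in\Gamma'_\delta$, the integer $u_j\cdot\gamma\xi$ is positive and congruent to $u_j\cdot\xi$ modulo $m$. So it is at least $u_j\cdot\xi$. Therefore
$$\sigma_0\subset\sigma:=\{u\in\mathcal C^+ : u\cdot\gamma\xi\ge u\cdot\xi\ \text{ for all }\gamma\in\Gamma'_\delta\}.$$

The Dirichlet cone $\sigma$ is rational polyhedral, and its translates and their faces form a $\Gamma'_\delta$-admissible fan [Lo, §4]. For type IV domains the fans at different zero-dimensional cusps can be chosen independently. So $\sigma$ occurs in a toroidal compactification of $\Gamma'\backslash\mathbb D$. Let $s$ be its zero-dimensional stratum, and take a chart $S$ at $s$. We may assume that $s$ is the only preimage of the fixed point of $U_\sigma$. By Theorem A, the fiber $\overline Q_s$ is a finite union of projective toric varieties.

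Let $x\in\overline P_c$, and take an arc through $x$ with generic point in $P$. Its period converges to $c$. So it lifts to the torus at this cusp with a vector of orders $u\in\mathcal C$. Changing the lift by $\Gamma_\delta$, we may assume that $u$ is interior to $\sigma_0$, and hence to $\sigma$. After a finite base change, the period lifts to an arc in $S$ through $s$, and the original arc lifts to $\overline Q$. Thus $\overline Q_s\to\overline P_c$ is surjective. Each component of $\overline P_c$ is then the image of a torus orbit closure.

Next let $w$ be an lc place whose center $Z$ lies in $\overline P_c$. Realize $w$ as a divisor on a projective birational model of $\overline P$, and normalize that model in $\mathbb C(\overline Q)$. Apply the preceding argument to an arc through a general point of $w$. Its lift passes through a general point of a divisor $w'$ over $w$, and has a limit in $\overline Q_s$. So $w'$ has a center on $\overline Q$. The orders of the monomials along $w'$ are proportional to those along the arc, so this center lies in $\overline Q_s$. By crepancy, $w'$ is an lc place of $(\overline Q,\Delta_Q)$. Its center is therefore a torus orbit closure, which maps onto $Z$.

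Finally, the Stein factorization of a morphism from a projective toric variety to a projective variety is toric, being defined by a semiample line bundle. This gives the required finite covers. ∎

## 7. Applications and connections with other works

### 7.1. A compactification without a choice of divisor

*Proof of Theorem D.* Fix a toroidal compactification $\overline F{}^\Sigma$, and cover it by finitely many charts as in Theorem B. For each chart, project the cones of $\operatorname{Sec}$ to $\sigma$. Choose a projective admissible refinement $\Sigma'$ of $\Sigma$ for which each of these finitely many projections is a union of cones.

Over a chart, $\overline P{}^{\Sigma'}$ is described by the fan with cones $\tau\cap\operatorname{pr}^{-1}(\tau')$, where $\tau\in\operatorname{Sec}$ and $\tau'\in\Sigma'$. Each of them projects onto a face of $\tau'$. Hence $\overline P{}^{\Sigma'}\to\overline F{}^{\Sigma'}$ is equidimensional.

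The base is normal, so the fibers form a family of cycles in $\overline P$ [Ko96, I.3.17 and I.3.21]. This gives a morphism $\overline F{}^{\Sigma'}\to\overline F{}^{\rm ch}$. Each cycle lies in one fiber of $\overline P\to\overline F{}^{\rm BB}$. So we obtain birational morphisms
$$\overline F{}^{\Sigma'}\longrightarrow\overline F{}^{\rm ch}\longrightarrow\overline F{}^{\rm BB}.$$
By [AE, Theorem 5.14], a normal compactification of a type IV arithmetic quotient which lies between a toroidal compactification and the Baily–Borel compactification is semitoroidal. ∎

The definition of $\overline F{}^{\rm ch}$ follows the Chow quotients of [KSZ], with linear systems in place of torus orbits. For principally polarized abelian varieties each linear system is a point, and the same definition gives the second Voronoi compactification [Al].

### 7.2. K3 surfaces of degree two

The morphism $\overline P{}^\Sigma\to\overline P$ need not be finite. Let a plane sextic degenerate to twice a smooth cubic. The K3 double cover degenerates to two planes glued along the cubic, and the preimage of any line gives a stable pair. These pairs form a three-dimensional stratum of Laza's space [La], and a divisor of $\overline P{}^\Sigma$ is contracted onto it. A similar loss of moduli is the reason that the Coxeter fan must be coarsened in [AT].

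### 7.3. Mirror symmetry

The constructions of [HKY, AAB] produce secondary fans and theta functions from a mirror variety. It is natural to expect that, for K3 surfaces, the fan $\operatorname{Sec}$ can be read off from the Mori fan of the Dolgachev–Nikulin–Voisin family studied in [HLL]. We do not prove this, and our basis $\vartheta_p$ is not canonical. The conjecture of [HKY] for log Calabi–Yau pairs of dimension at least three is also not addressed here.

For Calabi–Yau manifolds in general, Theorem A holds over any toroidal compactification of the base of a smooth family with unipotent local monodromy. The Torelli theorem enters only in Section 6, where it supplies a distinguished class of such bases.
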